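\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Non-algebraic Torsion Classes on the\\ Powers of a Projective Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
\begin{quote}
ABSTRACT. Let $X$ be any smooth complex projective variety whose integral cohomology has a summand $\Z/p$, in any degree. We prove that the integral Hodge conjecture fails for $X^3$. Under a bound on the dimension, which holds for all surfaces and threefolds and for all Godeaux--Serre quotients by $\Z/p$, a higher power of $X$ has a torsion class which lifts to complex cobordism and is still not algebraic. The obstruction is a real valued weight on mod $p$ cohomology. It comes from prismatic cohomology, and requires no hypothesis on the reduction of $X$.
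\end{quote}
}

All varieties in this paper are smooth, projective and connected. We fix a prime $p$, and write $H^*X$ for cohomology with coefficients in $\F_p$ and $\beta$ for the Bockstein. A class is {\em algebraic} if it comes from the Chow ring.

Field's computation of $CH^*BSO(2n)$ \cite{Field} is part of an effort, going back to Atiyah and Hirzebruch \cite{AH}, to decide by topology which torsion classes are algebraic. Totaro \cite{T1} factored the class map as
$$CH^*X\to MU^*X\otimes_{MU^*}\Z\to H^*(X,\Z).$$
The first arrow is an isomorphism for many classifying spaces \cite{T2}, among them $BSO(2n)$ \cite{Field,IY}. We show that projective varieties, which the classifying spaces were meant to model, behave very differently. The presence of torsion is by itself an obstruction to algebraicity on their powers.

\begin{theorem}\label{cube}
Let $X$ be a complex variety such that $\Z/p$ is a direct summand of $H^i(X,\Z)$ for some $i$. Then $X^3$ has an integral class of even degree and of order $p$ which is not algebraic, even modulo $p$. In particular the integral Hodge conjecture is false for $X^3$.
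\end{theorem}

The hypothesis just says that $\beta\neq0$ on $H^*X$. The variety may be simply connected, or rigid, or defined over a number field.

Cobordism does not account for this failure. Let $Q_0=\beta,Q_1,\dots$ be the Milnor operations.

\begin{theorem}\label{cob}
Let $X$ be as in Theorem \ref{cube}, and let $n\geq1$ be least with $Q_n=0$ on $H^*X$. For all large $k$, the variety $X^k$ has a non-algebraic integral class of even degree and order $p$ whose reduction is killed by every $Q_i$. If $\dim X<2p^n$, there is such a class which lifts to a class of order $p$ in $MU^*X^k$. Totaro's map for $X^k$ then misses a torsion class of even degree.
\end{theorem}

The bound always holds when $\dim X\leq3$, so the last statement covers every Enriques surface, every Godeaux surface with fundamental group $\Z/5$, and the Artin--Mumford threefolds. It also holds for Godeaux--Serre quotients by $\Z/p$ in every dimension $\geq2$.

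Both results are deduced from the following one.

\begin{theorem}\label{weight}
One can attach to each non-zero homogeneous class $h\in H^*X$, on each complex variety $X$, a real number $w(h)\geq0$ with the following properties. (Put $w(0)=-\infty$.)
\begin{enumerate}
\item[(W1)] $w(hh')\leq w(h)+w(h')$.
\item[(W2)] $w(\beta h)\leq w(h)$.
\item[(W3)] If $h\neq0$ has degree $2\dim X$, then $w(h)\geq\dim X$.
\item[(W4)] If the K\"unneth component of $u\in H^*(X_1\times\cdots\times X_k)$ in some multidegree is $h_1\times\cdots\times h_k$, then $w(u)\geq\sum w(h_i)$.
\item[(W5)] If $h$ is the class of a cycle of codimension $r$, then $w(h)\leq r$.
\end{enumerate}
\end{theorem}

Non-algebraic torsion classes with no topological explanation are known in a number of special families. Soul\'e and Voisin \cite{SV} found them on products with very general hypersurfaces, and Benoist and Ottem \cite{BO} and Colliot-Th\'el\`ene \cite{CT} on products with very general elliptic curves. Nearest to Theorem \ref{cube} are the examples of Diaz \cite{Diaz} and of Huryn and Newman \cite{HN} on certain products of two Enriques surfaces, and that of Sato and Yamazaki \cite{SY} on the square of a particular surface. Each of these depends on a choice of the variety.

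The idea of obstructing mod $p$ cycles by passing to characteristic $p$ is due to Bloch and Esnault \cite{BE}. Farb, Kisin and Wolfson \cite{FKW} and Ambrosi, Newton and Pagano \cite{ANP} have used prismatic cohomology modulo $p$ for related purposes, on varieties with good reduction. Most of our work goes into removing that assumption.

Two limits should be stated. We prove nothing when all the cyclic summands of $p$-power order have order at least $p^2$. We also do not settle Totaro's conjecture \cite{T2} for classifying spaces with even cobordism, since (W3) needs a projective variety.

\section{Outline of the Proof}

Suppose first that $X$ has good reduction at $p$. Prismatic cohomology then gives a lattice in $H^*X\otimes C^\flat$, where $C^\flat$ is a valued field of characteristic $p$, and $w(h)$ measures how far $h$ lies outside this lattice. Algebraic classes have weight at most half their degree. The Bockstein raises the degree without raising the weight, so Poincar\'e duality produces a class whose weight is more than half its degree. This excess adds up in products, and on $X^3$ it is large enough to survive one more Bockstein.

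In general we take the limit over all models of $X$. Everything then goes through except the K\"unneth formula, because a model of $X\times Y$ need not be dominated by a product of models. Locally, we must show that blowing up the special fibre of $\Spec(V_1\otimes V_2)$, for valuation rings $V_1$ and $V_2$, almost does not change the cohomology of differential forms.

Section 2 sets up this problem, and section 3 solves it for the affine line over a valuation ring. In section 4 we treat $V_1\otimes V_2$. A class in the error term nearly dies on a perfectoid cover. After a generic translation that cover becomes a tube in affine space, and section 3 shows that almost nothing dies on a tube.

The weight is constructed in section 5. Sections 6 and 7 prove Theorems \ref{cube} and \ref{cob}, using only (W1)--(W5).

\section{Basic notation and results}

Let $C^\flat$ be the field of Hahn series over $\overline\F_p$ with real exponents. It is algebraically closed and spherically complete. Let $C$ be an untilt of characteristic zero, and fix an embedding $\C\subset C$. Base change to $C$ preserves $H^*X$, the Bockstein and cycle classes, so we construct $w$ for varieties over $C$.

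Write $O$ and $O^\flat$ for the rings of integers, $\m\subset O$ for the maximal ideal, and $v$ for the additive valuation. A complex is {\em almost zero} if the maximal ideal kills its cohomology. All $O$-algebras and $O$-schemes are flat over $O$, and $\widehat R$ is the $p$-adic completion of $R$. The letter $W$ denotes a non-zero $p$-adically complete valuation ring over $O$.

Let $Y$ be a quasi-compact separated $O$-scheme. A blow-up $Y'\to Y$ is {\em admissible} if its ideal is finitely generated and contains a power of $p$. Let $Z(Y)$ be the limit of the schemes $Y'/p$. This spectral space is the adic generic fibre of $Y$, with structure sheaf $\cO^+/p$, and its local rings have the form $W/p$ \cite{FK,Huber}. Let $\Omega^j$ be its sheaf of $j$-forms over $O/p$. Using derived exterior powers of the cotangent complex, put
$$L^j_Y=(\textstyle\bigwedge^jL_{Y/O})\otimes^L_OO/p,\qquad F^j(Y)=R\Gamma(Z(Y),\Omega^j),$$
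$$G^j(Y)=\mathrm{cone}\bigl(R\Gamma(Y,L^j_Y)\to F^j(Y)\bigr).$$
Thus $G^j$ is the error caused by blowing up. We write $G^j(R)$ when $Y=\Spec R$.

\begin{lemma}\label{basic}
(a) $G^j(R)$ is a functor of $\widehat R$. It commutes with filtered colimits and with localization.

(b) For any valuation ring $V$ over $O$, the complex $L_{V/O}$ is a torsion free module in degree zero. Hence $G^j(W)=0$.

(c) If $R\subset R'$ and $\m R'\subset R$, then $G^j(R)\to G^j(R')$ is an almost isomorphism.
\end{lemma}

\begin{proof}
The adic generic fibre depends only on $\widehat R$, and $L^j_R$ only on $R/p$. The rest of (a) follows from the description of $Z(Y)$ as a limit, which shows in particular that $F^j$ is a filtered colimit of cohomologies of quasi-coherent sheaves.

The first assertion of (b) is \cite[6.5.8, 6.5.20]{GR}. The second follows because $Z(W)=\Spec W/p$ is local.

In (c), $L_{R'/R}$ is almost zero \cite[\S2.5]{GR}. So are its positive exterior powers, since $\m$ is an idempotent union of principal ideals. This handles $L^j$. Over a local ring $W/p$ of $Z(R)$, the space $Z(R')$ is $\Spec W'/p$, where $W'$ is a localization of $W$ with $\m W'\subset W$. The Leray spectral sequence now handles $F^j$.
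\end{proof}

Part (c) allows us to replace $W$ by its localization of rank one.

We also need a comparison theorem for the syntomic complexes $\F_p(j)$ of \cite[\S8]{BL}. These commute with filtered colimits of rings \cite[8.4.11]{BL}.

\begin{theorem}[Bouis \cite{Bouis}; see also \cite{BM}]\label{bouis}
The natural map
$$\F_p(j)(W)\to R\Gamma_{et}(W[1/p],\mu_p^{\otimes j})$$
is an isomorphism on cohomology in degrees $\leq j-2$.
\end{theorem}

\section{The disc}

\begin{proposition}\label{disc}
$G^j(W[t])$ is almost zero for all $j$.
\end{proposition}

For $j=0$, results of this kind go back to Bartenwerfer \cite{Bar}. Our proof follows a class down the Berkovich disc, using the key polynomials of MacLane \cite{ML}. We first examine one kind of blow-up.

Take $0\neq\delta\in\m$ and $N\geq1$. Let $\cT\to\Spec O[T]$ be the admissible blow-up covered by the annuli $\Spec O[T/\delta^l,\delta^{l+1}/T]$, for $0\leq l<N$, and the disc $\Spec O[T/\delta^N]$.

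\begin{lemma}\label{chain}
Let $A$ be a flat $O[T]$-algebra and $Y=\cT\times_{O[T]}A$. The cohomology of the cone of $G^j(A)\to G^j(Y)$ is killed by $\delta^{j^2}$.
\end{lemma}

\begin{proof}
Let $\omega$ be the line bundle on $\cT$ generated by $dT/T$ on the annuli and by $dT/\delta^N$ on the disc. On an annulus $uu'=\delta$ we have $L_{\cT/O}=(u,u')\omega$. Hence $\delta\omega\subset L_{\cT/O}\subset\omega$, and multiplication by $\delta$ on $L=L_{\cT/O[T]}$ factors through $E=[\cO\xrightarrow{dT}\omega]$. Therefore multiplication by $\delta^s$ on $\bigwedge^sL$ factors through $\bigwedge^sE=E[s-1]$, for $s\geq1$.

Modulo $p$ only consecutive charts meet, and the \v Cech complex can be computed one power of $T$ at a time. It gives $R\Gamma(\cO/p)=(O/p)[T]$ and $R\Gamma(\omega/p)=(O/p)[T]\,dT$. So $R\Gamma(E/p)=0$.

Now $R\Gamma(Y,L^j_Y)$ is filtered with graded pieces $L_A^{j-s}\otimes^L_{O[T]}R\Gamma(\cT,\bigwedge^sL)$ for $0\leq s\leq j$. The piece $s=0$ is $L^j_A$, and each other piece is killed by $\delta^s$. Since $F^j(Y)=F^j(A)$, the lemma follows.
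\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
We may assume that $W$ has rank one. Let $K$ be its fraction field. Consider the multiplicative seminorms $x$ on $K[t]$ which extend the absolute value of $K$ and have $|t|_x\leq1$. Let $A_x$ be the unit ball of $x$. Then $\overline A_x=A_x/\m A_x$ is a domain, and $A_x=W[t]$ when $x$ is the Gauss norm.

Let $\p$ be a non-zero prime of $\overline A_x$. Choose $\phi$ of least degree with $|\phi|_x=1$ and $\bar\phi\in\p$. If $f=q\phi+r$ with $\deg r<\deg\phi$, then $|f|_x=\max(|q|_x,|r|_x)$. For otherwise a scalar multiple of $r$ would contradict the choice of $\phi$. It follows that
\begin{equation}\label{key}
A_x=\bigoplus_{l\geq0}M\phi^l,\qquad M=\{a\in A_x:\deg a<\deg\phi\},
\end{equation}
and that $\p=(\bar\phi)$. Thus $\overline A_x$ is a principal ideal domain, possibly a field. Also $A_x$ is flat over $O[T]$ via $T\mapsto\phi$.

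For $0\neq c\in\m$, (\ref{key}) shows that the ring $A_x[\phi/c]$ is the unit ball of the seminorm $\sum a_l\phi^l\mapsto\max|a_l|_x|c|^l$. Its reduction modulo $\m$ is a polynomial ring over $\overline A_x/\p$. So this seminorm is multiplicative, and $A_x[\phi/c]=A_{x'}$ for some $x'<x$.

The localization of $A_x$ at $\m A_x$ has a valuation ring as its completion, so $G^j$ vanishes there. Since $\overline A_x$ is a principal ideal domain, we get
\begin{equation}\label{sum}
H^*G^j(A_x)=\bigoplus_{\p\neq0}H^*G^j(A_x)_\p .
\end{equation}

Fix $\xi\in H^iG^j(W[t])$. The {\em exponent} of a class is the infimum of $v(a)$ over all $a\in O$ which kill it. Let $\nu(x)$ be the exponent of the image of $\xi$ in $H^iG^j(A_x)$. Clearly $\nu(x')\leq\nu(x)$ when $x'\leq x$. We claim that {\em if $\nu(x)>0$, then $\nu(x')=\nu(x)$ for some $x'<x$.}

By (\ref{sum}) there is a $\p$ such that $\xi$ still has exponent $\nu(x)$ over $A=(A_x)_\p$. Choose $\phi$ as above. The ring $\bigcup_{c\in\m}A[c/\phi]$ is the inverse image in $A[1/\phi]$ of the discrete valuation ring $A/\m A$. Its completion is therefore a composite valuation ring. By Lemma \ref{basic}, $\xi$ dies over $A[c/\phi]$ for some non-zero $c\in\m$. Define $x'$ by $A_{x'}=A_x[\phi/c]$.

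Write $c=\delta^N$, and form $Y$ as in Lemma \ref{chain}. Then $Y=U\cup D$, where $U$ is the union of the annuli and $D=\Spec A[\phi/c]$. Modulo $p$, the intersection $U\cap D$ is a localization of $D$. So $H^{i-1}G^j(D)\to H^{i-1}G^j(U\cap D)$ is onto, by (\ref{sum}) for $x'$. The Mayer--Vietoris sequence gives an injection
$$H^iG^j(Y)\to H^iG^j(U)\oplus H^iG^j(D).$$
Since $U$ maps to $\Spec A[c/\phi]$, the class $\xi$ dies on $U$. Lemma \ref{chain} now shows that $\nu(x)\leq\nu(x')+j^2v(c)/N$. Letting $N$ grow proves the claim.

Next, let $x$ be the pointwise infimum of a chain $x_\alpha$ on which $\nu$ is constant. Then $\m A_x\subset\bigcup A_{x_\alpha}\subset A_x$, so $\nu(x)$ has the same value by Lemma \ref{basic}. By Zorn's lemma there is a minimal $x$ for which $\nu(x)$ equals the exponent of $\xi$. The claim forces this exponent to be zero.
\end{proof}

\section{Products of valuation rings}

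In this section $c$ is a non-zero element of $\m$, and $e$ is a number of variables. A complex depending on our data is {\em small} if its $i$-th cohomology is killed by $c^N$, where $N$ depends only on $i$, on $e$, and on the degree $j$ of the forms. At the end we let $v(c)$ tend to zero.

A {\em tube} over $R$ is an algebra
$$R'=R[x_1,\dots,x_e,y_1,\dots,y_e]/(f_l(x_l)-c^3y_l)_{1\leq l\leq e}$$
with each $f_l$ monic of positive degree. It is free over $R[y]$, and $\bigwedge^sL_{R'/R}$ is a complex of flat $R$-modules in degrees $[-s,0]$. The ring $R[y]$ is itself a tube, with $f_l=x_l$.

\begin{lemma}\label{tube}
Let $R'$ be a tube over $R$. Then $G^j(R')$ receives a map with small cone from a complex with a finite increasing filtration, whose graded pieces are
$$G^{j-s}(R)\otimes_R\textstyle\bigwedge^sL_{R'/R},\qquad 0\leq s\leq j.$$
On the piece $s=0$ this is the natural map. In particular $G^j(R')$ is small when $R=W$.
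\end{lemma}

\begin{proof}
We first show that for a given $e$ the last assertion implies the others. Let $\pi:Z(R')\to Z(R)$ be the projection, and let $\mathcal B=(\cO^+/p)\otimes_RR'$, a sheaf on $Z(R)$. The cone of $\bigwedge^jL_{\mathcal B/(O/p)}\to R\pi_*\Omega^j$ has stalks $G^j(W\otimes_RR')$. These are small and lie in degrees $\geq-j-1$, so the cohomology of the cone is small. Now compare the transitivity filtrations of $\bigwedge^jL_{\mathcal B/(O/p)}$ and $L^j_{R'}$. Their graded pieces are obtained from $\Omega^{j-s}$ and $L^{j-s}_R$ by tensoring with $\bigwedge^sL_{R'/R}$. This commutes with cohomology, by flatness, and we get the stated filtration.

Adjoining the variables one pair at a time, it remains to treat $R=W$ and $e=1$. Let $Y\subset\mathbb P^1_{W[x]}$ be the blow-up of the regular sequence $(f,c^3)$. Then $\Spec R'$ is one of its two standard charts, and $R\Gamma(Y,\cO)=W[x]$. On each chart $L_{Y/W[x]}$ is the cone of multiplication by a divisor of $c^3$. So $L^j_{W[x]}\to R\Gamma(Y,L^j_Y)$ has small cone, and $G^j(Y)$ is small by Proposition \ref{disc}.

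By Lemma \ref{basic}(a), $G^j$ defines a quasi-coherent complex $\mathcal G$ on $Y$. We have $c^3\cO\subset\cO(1)=(f,c^3)\cO\subset\cO$. Hence multiplication by $c^3$ on $\mathcal G(-1)$ factors through $\mathcal G$, and $R\Gamma(\mathcal G(-1))$ is small too. Beilinson's triangle on $\mathbb P^1_{W[x]}$,
$$R\Gamma(\mathcal G(-1))\otimes\cO(-1)\to R\Gamma(\mathcal G)\otimes\cO\to\mathcal G,$$
shows that the sections of $\mathcal G$ over a standard chart are small.
\end{proof}

Put $P=O[t_1^{\pm1},\dots,t_e^{\pm1}]$. We call units $t_1,\dots,t_e$ of $R$ {\em coordinates} if $L_{R/P}$ has the same derived $p$-completion as a module killed by $c$. Coordinates can be translated.

\begin{lemma}\label{translate}
If $t_1,\dots,t_e$ are coordinates on $R$, there is an $O$-algebra map $\tau:\widehat R\to\widehat{R[y]}$ with $\tau(t_l)=t_l+c^3y_l$, which becomes the identity on setting $y=0$.
\end{lemma}

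\begin{proof}
Make $A=\widehat{R[y]}$ a $P$-algebra by $t_l\mapsto t_l+c^3y_l$. The obvious map $R\to A/c^3$ is $P$-linear. Suppose given a $P$-algebra map $R\to A/c^m$ with $m\geq3$. The obstruction to lifting it modulo $c^{2m-1}$ lies in $\mathrm{Ext}^1(L_{R/P},c^mA/c^{2m-1}A)$. Its image in $\mathrm{Ext}^1(L_{R/P},c^{m-1}A/c^{2m-2}A)$ is the obstruction to lifting $R\to A/c^{m-1}$ modulo $c^{2m-2}$.

Both coefficient modules are isomorphic to $A/c^{m-1}$, and the map between them is multiplication by $c$. So the second obstruction vanishes. Since $2m-2>m$, iteration converges to a $P$-algebra map $\tau$.

Setting $y=0$ gives an endomorphism $\tau_0$ of $\widehat R$ which fixes the $t_l$ and is the identity modulo $c^2$. It is an automorphism, and we replace $\tau$ by $\tau\tau_0^{-1}$.
\end{proof}

For $q$ a power of $p$, put
$$R_q=R[x]/(x_l^q-t_l),\qquad T_q=R[x,y]/(x_l^q-t_l-c^3y_l),\qquad R_\infty=\varinjlim R_q .$$
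Then $T_q$ is a tube over $R$. The map $\tau$ extends to $\tau_q:\widehat{R_q}\to\widehat{T_q}$ with $x_l\mapsto x_l$, and setting $y=0$ is a left inverse of $\tau_q$. Note also that $L^1_{P_\infty}=0$. Therefore multiplication by $c$ is zero on $L^1_{R_\infty}$, and $L^j_{R_\infty}$ is small for $j>0$.

From now on $V$, $V_1$ and $V_2$ are completions of rank one valuation rings over $O$, in fields of finite transcendence degree over $C$. Towers like the next one are used by He \cite{He}. We need the error to be arbitrarily small.

\begin{lemma}\label{tower}
For $v(c)$ sufficiently small, $V$ has coordinates, their number $e$ being independent of $c$, with the following property. The ring $V_\infty$ is a domain, its normalization $V'$ is a valuation ring with perfectoid completion, and $V_\infty/p\to V'/p$ has small cone.
\end{lemma}

\begin{proof}
Write $V=\widehat{V_0}$. The module $\Omega^1_{V_0/O}\otimes V$ is torsion free of finite rank. Let $M$ be its quotient by the largest divisible submodule. Then $M$ is a bounded lattice in a vector space over $V[1/p]$, say of dimension $e$, and it is the completion of $L_{V/O}$. It is generated by differentials of units. Choose units $t_l$ for which the norm of $dt_1\wedge\cdots\wedge dt_e$ is within a factor $|c|$ of its supremum. Cramer's rule gives $cM\subset\bigoplus V\,dt_l$, so the $t_l$ are coordinates.

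If $\prod t_l^{a_l}$ is a $p$-th power, then $\sum a_l\,dt_l/t_l\in pM\subset(p/c)\bigoplus V\,dt_l$. For $v(c)<v(p)$ this forces $p$ to divide every $a_l$. By Kummer theory $V_\infty[1/p]$ is a field. Since $V$ is complete, $V'$ is a valuation ring.

The complex $G^j(V_q)$ is a retract of $G^j(T_q)$, which is small by Lemma \ref{tube}. So $G^j(V_\infty)$ is small. Now $Z(V_\infty)=Z(V')$. Taking $j=0$, we see that $V_\infty/p\to V'/p$ has small cone. Taking $j=1$, we see that $c^N\Omega^1_{V'/O}\subset p\,\Omega^1_{V'/O}$, with $N$ depending only on $e$.

For $Nv(c)<v(p)$ it follows that $\Omega^1_{V'/O}$ is divisible. Let $\overline V$ be the valuation ring of an algebraic closure. The image of $\Omega^1_{V'/O}\otimes\overline V$ in the torsion free module $\Omega^1_{\overline V/O}$ is divisible, with torsion cokernel. Hence $\Omega^1_{\overline V/V'}=0$. This means that $V'$ is deeply ramified, so Frobenius is onto on $V'/p$ \cite[6.6.6]{GR}.
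\end{proof}

\begin{proposition}\label{product}
$G^j(V_1\otimes_OV_2)$ is almost zero for all $j$.
\end{proposition}

\begin{proof}
Put $R=V_1\otimes V_2$. The coordinates of Lemma \ref{tower} on the two factors together are coordinates on $R$. Let $S=V_1'\otimes V_2'$. It is integral over $R_\infty$ with the same generic fibre, so $F^j(R_\infty)=F^j(S)$. By flatness, $R_\infty/p\to S/p$ has small cone.

The completion of $S$ is perfectoid. Hence $F^0(S)$ is almost isomorphic to $S/p$, and Frobenius is onto on $\cO^+/p$ \cite[Theorem 6.3]{Sch}. The latter gives $F^j(S)=0$ for $j>0$. We conclude that $G^j(R_\infty)$ is small for every $j$.

We now argue by induction on $j$. By the inductive hypothesis and Lemma \ref{tube}, the maps
$$G^j(R)\otimes_RR[y]\to G^j(R[y]),\qquad G^j(R)\otimes_RT_q\to G^j(T_q)$$
have small cones. As $T_q$ is free over $R[y]$, with $1$ in a basis, the kernel of
\begin{equation}\label{ker}
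H^iG^j(R[y])\to H^iG^j(T_q)
\end{equation}
is killed by some $c^{N'}$, with $N'$ independent of $q$ and $c$.

Let $\xi\in H^iG^j(R)$. Since $G^j(R_\infty)$ is small, $c^N\xi$ dies over some $R_q$. Applying $\tau_q$ shows that $\tau(c^N\xi)$ is in the kernel of (\ref{ker}). So $c^{N+N'}\tau(\xi)=0$, and setting $y=0$ gives $c^{N+N'}\xi=0$. Here $N+N'$ is independent of $c$, and $v(c)$ is as small as we please.
\end{proof}

\section{The weight of a class}

Let $(A_{\inf},(d))$ be the perfect prism with $A_{\inf}/d=O$, so that $A_{\inf}/p=O^\flat$. Choose $\mu\in O^\flat$ with $\mu^{p-1}=d$. Write $\Delta$ for derived prismatic cohomology relative to $A_{\inf}$. We use the following facts from \cite{BS} and \cite[\S\S4.1, 5.1]{BL}, with Breuil--Kisin twists trivialized.
\begin{enumerate}
\item[(i)] $\Delta_R/(p,d)$ has an exhaustive increasing filtration $\mathrm{Fil}_j$, $j\geq0$, with graded pieces $L^j_R[-j]$. The functor $\Delta$ takes tensor products to completed tensor products.
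\item[(ii)] The Frobenius $\varphi^*\Delta_R\to\Delta_R$ carries the step $N^r$ of the Nygaard filtration into $d^r\Delta_R$, and $(N^j/N^{j+1})/p=\mathrm{Fil}_j$.
\item[(iii)] If $R$ is perfectoid, then $\Delta_R=A_{\inf}(R)$.
\end{enumerate}

Let $X$ be a variety over $C$. Let $\cX$ run over the admissible blow-ups of a flat projective model. These are cofinal among all projective models, so $Z(X)=Z(\cX)$ and $F^j(X)=F^j(\cX)$ are well defined. The spaces $\cX/p$ and $Z(X)$ have cohomological dimension at most $\dim X$, so their cohomology may be computed from stalks even for unbounded complexes. By Lemma \ref{basic}(b), $F^j(X)=\varinjlim R\Gamma(\cX,L^j_\cX)$.

Let $D(X)$ be the derived $d$-completion of $\varinjlim R\Gamma(\cX,\Delta)/p$. It is a complex of $O^\flat$-modules with products, a Frobenius, and a linear Bockstein. By (i), $D(X)/d$ is filtered with graded pieces $F^j(X)[-j]$.

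\begin{proposition}\label{kunneth}
$D(X)\widehat\otimes_{O^\flat}D(Y)\to D(X\times Y)$ is an almost isomorphism.
\end{proposition}

\begin{proof}
Both sides are complete, so we may work modulo $d$. By (i) it suffices to show that $\varinjlim G^j(\cX\times\cY)$ is almost zero. This is the cohomology of a complex of sheaves on $\varprojlim(\cX\times\cY)/p$. Its stalks are localizations of complexes $G^j(W_1\otimes W_2)$, where $W_1$ and $W_2$ belong to points of $Z(X)$ and $Z(Y)$. They are almost zero by Lemma \ref{basic}(c) and Proposition \ref{product}.
\end{proof}

By (iii), evaluation on affinoid perfectoids maps $R\Gamma(\cX,\Delta)$ to the pro-\'etale cohomology $R\Gamma(X,\mathbb A_{\inf})$. Modulo $p$ the latter is almost isomorphic to $R\Gamma(X,\F_p)\otimes O^\flat$, by Scholze's primitive comparison theorem \cite[Theorem 5.7]{BMS}. Let $\m^\flat$ be the maximal ideal of $O^\flat$. The functor $R\mathrm{Hom}(\m^\flat,-)$ inverts almost isomorphisms, and it fixes $O^\flat$ by spherical completeness. We obtain a natural map
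$$\gamma:D(X)\to R\Gamma(X,\F_p)\otimes O^\flat$$
which respects products, Frobenius and Bocksteins. On the right Frobenius acts through $O^\flat$.

\begin{definition}
Let $\Lambda(X)\subset H^*X\otimes O^\flat$ be the image of $\gamma$ on cohomology. For homogeneous $h\in H^*X\otimes C^\flat$ put
$$\|h\|=\inf\{|\lambda|:h\in\lambda\Lambda(X)\}=|\mu|^{-w(h)}.$$
\end{definition}

Let $\Psi$ be the derived direct image of $\F_p$ from the \'etale site of the adic space of $X$ to the space $Z(X)$. Its cohomology is $H^*X$, and its stalks are $R\Gamma_{et}(W[1/p],\F_p)$ \cite{Huber}.

\begin{lemma}\label{leray}
If $h\in H^iX$ comes from $H^i(Z(X),\tau^{\leq r}\Psi)$, then $w(h)\leq r+2$.
\end{lemma}

\begin{proof}
Put $j=r+2$, and trivialize $\mu_p$ by a root of unity $\zeta$. The complexes $\F_p(j)$ on the completions of the models give a complex on $Z(X)$ with stalks $\F_p(j)(W)$. It maps to $\Psi$, and by Theorem \ref{bouis} this map is an isomorphism on $\tau^{\leq r}$. So $h$ comes from the syntomic cohomology in weight $j$ of some model.

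There is a natural map $\F_p(j)\to\Delta/p$. Locally on perfectoid rings $\F_p(j)$ is generated by $\zeta^{\otimes j}$, which this map sends to $\mu^j$ times a unit of $O^\flat$ \cite[\S\S2.6, 8.3]{BL}. Its composite with $\gamma$ is therefore $\mu^j$ times the \'etale comparison map, up to that unit. Hence $\mu^jh\in\Lambda(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight}]
Lemma \ref{leray} with $r=i$ shows that $w$ is finite. Since $\Lambda(X)\subset H^*X\otimes O^\flat$, the function $\|\cdot\|$ is a norm, and $w\geq0$ on non-zero classes of $H^*X$. The lattice $\Lambda(X)$ is closed under products and under $\beta$. This gives (W1) and (W2).

For (W3), let $m=\dim X$. By (ii), $\varphi^*D(X)/N^m$ has a finite filtration with graded pieces $F^j(X)[-j]$, $j<m$. It has no cohomology in degree $2m$. So every class in $H^{2m}\varphi^*D(X)$ comes from $N^m$, and Frobenius carries $\Lambda^{2m}(X)$ into $d^m\Lambda^{2m}(X)$. If $\lambda h\in\Lambda(X)$, it follows that $\lambda^pd^{-m}h\in\Lambda(X)$. This says $\|h\|\leq|d|^m\|h\|^p$. As $\|h\|\neq0$, we get $\|h\|\geq|\mu|^{-m}$.

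For (W4), call a linear form on $H^iX\otimes C^\flat$ {\em integral} if it takes $\Lambda^i(X)$ into $O^\flat$. By the Hahn--Banach theorem, $\|h\|$ is the supremum of $|\ell(h)|$ over integral forms $\ell$. So it is enough to show that if $\ell$ and $\ell'$ are integral forms for $X$ and $Y$, then $\ell\otimes\ell'$, extended by zero on the other K\"unneth components, is integral.

Let $\ell'$ have degree $i'$. The $O^\flat$-module $O^\flat$ has injective dimension one, by spherical completeness. So the form $\ell'\gamma$ on $H^{i'}D(Y)$ is induced by a map of complexes $\tilde\ell:D(Y)\to O^\flat[-i']$. Let $u$ be a class of $D(X)\widehat\otimes D(Y)$. Then $(\gamma\otimes1)u$ lies in $H^*X\otimes H^*D(Y)$, and therefore
$$(1\otimes\ell')(\gamma\otimes\gamma)u=(1\otimes\tilde\ell)(\gamma\otimes1)u=\gamma\bigl((1\otimes\tilde\ell)u\bigr)\in\Lambda(X).$$
Thus $(\ell\otimes\ell')(\gamma\otimes\gamma)u\in O^\flat$. By Proposition \ref{kunneth} the classes $(\gamma\otimes\gamma)u$ include all of $\m^\flat\Lambda(X\times Y)$. So $\ell\otimes\ell'$ is integral.

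For (W5), let $\epsilon$ be the map from the \'etale site of $X$ to its Zariski site. By the Gersten resolution of Bloch and Ogus \cite{BlO}, the class $h$ of a cycle of codimension $r$ comes from $H^{2r}(X,\tau^{\leq r}R\epsilon_*\F_p)$. Pulling back to $Z(X)$ and using Lemma \ref{leray}, we get $w(h)\leq r+2$. Apply this to $h\times\cdots\times h$ on $X^k$. By (W4), $k\,w(h)\leq kr+2$ for every $k$, so $w(h)\leq r$.
\end{proof}

\section{$X^3$, a non-algebraic class}

Write $\tilde\beta$ for the integral Bockstein. If $\beta\neq0$ on $H^*X$, Poincar\'e duality gives classes $a$ and $b$ such that $\beta a\cdot b$ is non-zero of top degree. Their degrees have opposite parity. The Bockstein into the top degree is zero, so $a\cdot\beta b\neq0$ as well. We may therefore name them so that $a$ has odd degree. Theorem \ref{cube} now follows from a more exact statement.

\begin{theorem}
At least one of the classes $\tilde\beta(a\times a\times a)$ and $\tilde\beta(a\times b\times b)$ is not algebraic modulo $p$.
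\end{theorem}

\begin{proof}
Define the {\em excess} of a class by $\varepsilon(h)=2w(h)-\deg h$. By (W5), algebraic classes have excess at most zero. Put $s=\varepsilon(\beta a)$. From (W2), and from (W1) with (W3), we have
\begin{equation}\label{excess}
\varepsilon(a)\geq s+1,\qquad\varepsilon(b)\geq-s.
\end{equation}
The classes $u=\beta(a\times a\times a)$ and $u'=\beta(a\times b\times b)$ have even degree. They have K\"unneth components $\beta a\times a\times a$ and $\beta a\times b\times b$. So (W4) gives
$$\varepsilon(u)\geq3s+2,\qquad\varepsilon(u')\geq-s.$$
If $s\geq0$ the first is positive, and if $s<0$ the second is.
\end{proof}

\section{Some Cobordism Theory}

It remains to find non-algebraic classes which topology cannot detect. Let $P(n)$ be the ring spectrum $BP/(p,v_1,\dots,v_{n-1})$, with $P(0)=BP$. It has a multiplicative map to mod $p$ cohomology \cite{Str}. The connecting map $P(i+1)\to\Sigma^{2p^i-1}P(i)$ covers $Q_i$, up to a unit, and the first possible differential in the Atiyah--Hirzebruch spectral sequence for $P(n)$ is $v_nQ_n$ \cite{Yagita}. The use of these connecting maps to produce cobordism classes is standard; see \cite{Tam}.

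\begin{proof}[Proof of Theorem \ref{cob}]
The operations $Q_i$ are anticommuting derivations of square zero, and $Q_{i+1}$ is the commutator of $Q_i$ with a Steenrod power. Hence $Q_i=0$ on every power of $X$ for $i\geq n$. For $i<n$ choose $h_i\in H^*X$ with $Q_ih_i\neq0$. By (\ref{excess}), one of $a$ and $b$ has excess at least $1/2$. Call it $y$, and put
$$z_m=h_0\times\cdots\times h_{n-1}\times g\times y^{\times m},\qquad u_m=Q_0Q_1\cdots Q_{n-1}z_m.$$
Here $g$ is $1$ or $a$, chosen so that $u_m$ has even degree. The class $u_m$ lives on $X^{n+1+m}$. It is killed by all the $Q_i$, and it is the reduction of an integral class killed by $p$.

Consider the terms of $u_m$ in which the degree of each $h_i$ has been raised by $\deg Q_i$. Each of the first $n$ factors must receive an operation, hence exactly one. Since the degrees of the $Q_i$ are distinct, there is only one such term. So $u_m$ has the K\"unneth component
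$$\pm\,Q_0h_0\times\cdots\times Q_{n-1}h_{n-1}\times g\times y^{\times m}.$$
By (W4), $\varepsilon(u_m)\geq m/2-B$ for a constant $B$. Thus $u_m$ is not algebraic once $m>2B$.

Now assume $\dim X<2p^n$, and consider the spectral sequence for $P(n)^*X$. Since $Q_n=0$, a non-zero differential has length at least $4p^n-3$. No differential leaves degree zero. None enters degree $2\dim X$, because $X$ is oriented for $P(n)$. So a non-zero differential would have length at most $2\dim X-2\leq4p^n-4$. The spectral sequence therefore collapses, and every class of $H^*X$ lifts to $P(n)^*X$.

Taking products, $z_m$ lifts to $P(n)$. Applying the $n$ connecting maps gives a class in $BP^*X^{n+1+m}$ which is killed by $p$ and reduces to a unit multiple of $u_m$. Since $BP$ is a summand of $MU_{(p)}$, this is a class of order $p$ in complex cobordism. Its image in integral cohomology is the class required.
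\end{proof}

Finally, let $X$ be a Godeaux--Serre quotient by $\Z/p$ of dimension at least two. Then $H^i(B\Z/p)$ injects into $H^iX$ for $i\leq\dim X$. The generator $a$ of $H^1$ has $Q_ia=(\beta a)^{p^i}$, which is non-zero on $X$ whenever $2p^i\leq\dim X$. So $\beta\neq0$, and $Q_n=0$ forces $\dim X<2p^n$. All of Theorem \ref{cob} therefore applies to $X$, although Totaro's map is an isomorphism for every power of $B\Z/p$ \cite{T2}.

\begin{thebibliography}{99}

\bibitem{ANP} E. Ambrosi, R. Newton and M. Pagano, Wild Brauer classes via prismatic cohomology, arXiv:2509.22025.

\bibitem{AH} M. Atiyah and F. Hirzebruch, Analytic cycles on complex manifolds, {\em Topology} 1 (1962).

\bibitem{Bar} W. Bartenwerfer, Die erste ``metrische'' Kohomologiegruppe glatter affinoider R\"aume, {\em Indag. Math.} 40 (1978).

\bibitem{BO} O. Benoist and J. C. Ottem, Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero, {\em Comment. Math. Helv.} 95 (2020).

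\bibitem{BL} B. Bhatt and J. Lurie, Absolute prismatic cohomology, arXiv:2201.06120.

\bibitem{BM} B. Bhatt and A. Mathew, Syntomic complexes and $p$-adic \'etale Tate twists, arXiv:2202.04818.

\bibitem{BMS} B. Bhatt, M. Morrow and P. Scholze, Integral $p$-adic Hodge theory, {\em Publ. Math. IH\'ES} 128 (2018).

\bibitem{BS} B. Bhatt and P. Scholze, Prisms and prismatic cohomology, {\em Ann. of Math.} 196 (2022).

\bibitem{BE} S. Bloch and H. Esnault, The coniveau filtration and non-divisibility for algebraic cycles, {\em Math. Ann.} 304 (1996).

\bibitem{BlO} S. Bloch and A. Ogus, Gersten's conjecture and the homology of schemes, {\em Ann. Sci. \'ENS} 7 (1974).

\bibitem{Bouis} T. Bouis, Cartier smoothness in prismatic cohomology, arXiv:2211.16371.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique, arXiv:1802.04372.

\bibitem{Diaz} H. Diaz, On the integral Hodge conjecture for varieties with trivial Chow group, arXiv:2204.13818.

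\bibitem{FKW} B. Farb, M. Kisin and J. Wolfson, Essential dimension via prismatic cohomology, {\em Duke Math. J.} 173 (2024).

\bibitem{Field} R. Field, The Chow ring of the classifying space $BSO(2n,\C)$, arXiv preprint, November 2004.

\bibitem{FK} K. Fujiwara and F. Kato, {\em Foundations of Rigid Geometry I}, EMS, 2018.

\bibitem{GR} O. Gabber and L. Ramero, {\em Almost Ring Theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{He} T. He, The $p$-adic Galois cohomology of valuation fields, arXiv:2502.14858.

\bibitem{Huber} R. Huber, {\em \'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces}, Vieweg, 1996.

\bibitem{HN} J. Huryn and W. Newman, On the torsion in the Chow motive of an Enriques surface, arXiv:2609.04360.

\bibitem{IY} K. Inoue and N. Yagita, The complex cobordism of $BSO_n$, {\em Kyoto J. Math.} 50 (2010).

\bibitem{ML} S. MacLane, A construction for absolute values in polynomial rings, {\em Trans. AMS} 40 (1936).

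\bibitem{SY} K. Sato and T. Yamazaki, Torsion birational motives of surfaces and unramified cohomology, arXiv:2309.00430.

\bibitem{Sch} P. Scholze, Perfectoid spaces, {\em Publ. Math. IH\'ES} 116 (2012).

\bibitem{SV} C. Soul\'e and C. Voisin, Torsion cohomology classes and algebraic cycles on complex projective manifolds, {\em Adv. Math.} 198 (2005).

\bibitem{Str} N. Strickland, Products on $MU$-modules, {\em Trans. AMS} 351 (1999).

\bibitem{Tam} H. Tamanoi, The image of the $BP$ Thom map for Eilenberg--MacLane spaces, {\em Trans. AMS} 349 (1997).

\bibitem{T1} B. Totaro, Torsion algebraic cycles and complex cobordism, {\em J. AMS} 10 (1997).

\bibitem{T2} B. Totaro, The Chow ring of a classifying space, {\em Proc. Sympos. Pure Math.} 67 (1999).

\bibitem{Yagita} N. Yagita, On relations between Brown--Peterson cohomology and the ordinary mod $p$ cohomology theory, {\em Kodai Math. J.} 7 (1984).

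\end{thebibliography}

\end{document}
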